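\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Claim}[subsection]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bbA{\mathbb{A}}
\newcommand\calB{\mathcal{B}}
\newcommand\calH{\mathcal{H}}
\newcommand\calJ{\mathcal{J}}
\newcommand\calO{\mathcal{O}}
\newcommand\calS{\mathcal{S}}
\newcommand\calZ{\mathcal{Z}}
\newcommand\grm{\mathfrak{m}}
\newcommand\oX{\overline{X}}
\newcommand\oDel{\overline{\Delta}}
\newcommand\tDel{\widetilde{\Delta}}
\newcommand\tB{\widetilde{B}}
\newcommand\hS{\widehat{\calS}}
\newcommand\Salg{\calS^{\mathrm{alg}}}
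\newcommand\Wh{\operatorname{Wh}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ass{\operatorname{Ass}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\val{\operatorname{val}}
\newcommand\Eis{\operatorname{Eis}}
\newcommand\x{\times}
\newcommand\ten{\otimes}

\begin{document}

\title[Schwartz space of the affine closure of $GL_n/U_P$]{Schwartz space of the affine closure of $GL_n/U_P$: locality, Howe duality and Poisson summation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-archimedean local field, let $G=GL_n(F)$ and let $P=MU_P$ be any parabolic subgroup. The program of Braverman and Kazhdan asks for a Schwartz space on the affine closure $\oX_P$ of $X_P=G/U_P$, which is in general a singular variety. We define it as the space of smooth functions of bounded support which, modulo functions of compact support, generate a representation of $G$ without Whittaker functionals. We prove the following.

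(a) This space is local on $\oX_P$, contains the basic function and is preserved by the normalized intertwining operators. It consists exactly of the smooth $L^2$-functions which have bounded support together with their Fourier transform.

(b) It satisfies Howe duality for the pair $(G,M)$, and the resulting correspondence is the isobaric sum of Langlands.

(c) Over a global function field it satisfies a Poisson summation formula.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

\subsection{Notation}
Throughout, $F$ is a non-archimedean local field, $\calO$ is its ring of integers, $q$ is the order of the residue field and $\psi$ is a non-trivial character of $F$. We use the self-dual measure on $F$ and on all root subgroups. Put $G=GL_n(F)$, $K_0=GL_n(\calO)$ and $\nu=|\det|$. Let
$$M=GL_{n_1}(F)\x\dots\x GL_{n_r}(F)$$
be a block diagonal subgroup and let $\calH(M)$ be its Hecke algebra. The set $\Ass(M)$ of parabolic subgroups $P=MU_P$ is in bijection with the set of orderings of the blocks. We write $P^-$ for the opposite parabolic, $\delta_P$ for the modulus character, and $i_P$, $r_P$ for the normalized induction and Jacquet functors.

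Let $N$ be the group of lower triangular unipotent matrices, with its standard generic character, again denoted by $\psi$. A smooth representation $V$ of a product of general linear groups is {\em degenerate} if its space of twisted coinvariants $V_{N,\psi}$ is zero.

\subsection{Functions on $X_P$}
Put $X_P=G/U_P$. The group $G$ acts on functions on $X_P$ on the left and $M$ acts on the right:
$$(gf)(x)=f(g^{-1}x),\qquad (fm)(x)=\delta_P(m)^{-1/2}f(xm^{-1}).$$
Both actions are unitary for the measure which equals $\delta_P(m)\,du\,dm$ on $U_{P^-}M$. A function is {\em smooth} if it is fixed by an open subgroup of $G\x M$. The smooth functions of compact support form a space $\calS_c(X_P)$.

Let $\oX_P$ be the closure of $X_P$ in the set of $F$-points of the affine closure of $G/U_P$; coordinates on it are given in \S\ref{coord}. A function on $X_P$ has {\em bounded support} if its support is relatively compact in $\oX_P$. A space of functions on $X_P$ is {\em local} if it is stable under multiplication by locally constant functions on $\oX_P$.

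\subsection{Fourier transforms}
For $P,Q\in\Ass(M)$ let
$$\Phi_{P,Q}:L^2(X_P)\to L^2(X_Q)$$
be the standard intertwining operator multiplied by Shahidi's local coefficient, so that it preserves Whittaker functionals (see \S\ref{inter}). It is a unitary isomorphism of $G\x M$-modules, and $\Phi_{Q,R}\Phi_{P,Q}=\Phi_{P,R}$.

\subsection{The problem}
According to \cite{BK2} and \cite{Sa}, a variety such as $\oX_P$ should carry an analogue of the Schwartz space of a vector space. It should be a local space of square integrable functions of bounded support. It should contain a basic function, be preserved by the Fourier transforms, and satisfy a Poisson summation formula.

For a Borel subgroup the Schwartz space was constructed in \cite{BK1}. For general $P$, Braverman and Kazhdan \cite{BK4} consider the two spaces
$$\calJ(G)\cdot\calS_c(X_P)\qquad\text{and}\qquad \calS'(X_P)=\sum_{Q\in\Ass(M)}\Phi_{Q,P}\,\calS_c(X_Q),$$
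where $\calJ(G)$ is their asymptotic Hecke algebra, and they compare the $M$-cuspidal parts. Away from the cuspidal part neither space has all the properties listed above. The first contains functions of unbounded support, already for $P=G$. The second is too small to be local, already for $GL_3$ (see \S\ref{examples}). We propose a third space, whose definition mentions neither $\calJ(G)$ nor the operators $\Phi_{P,Q}$.

\begin{Def}\label{def}
The {\em Schwartz space} $\calS(\oX_P)$ consists of the smooth functions $f$ on $X_P$ of bounded support such that the $G$-module generated by $f$ modulo $\calS_c(X_P)$ is degenerate.
\end{Def}

This is a $G\x M$-module containing $\calS_c(X_P)$. Let $f_P$ be the {\em basic function}. It is the convolution of the characteristic function of $K_0U_P/U_P$ with the spherical function on $M$ whose Satake transform at $\pi=\pi_1\ten\dots\ten\pi_r$ is $\prod L(1,\pi_i\x\pi_j^\vee)$. The product is over the pairs such that $i$ precedes $j$ in $P$, and each factor is expanded in a geometric series.

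\begin{Thm}\label{main}
\begin{enumerate}
\item The space $\calS(\oX_P)$ is local.
\item It is contained in $L^2(X_P)$, and $\Phi_{P,Q}$ maps it onto $\calS(\oX_Q)$.
\item A smooth function $f\in L^2(X_P)$ lies in $\calS(\oX_P)$ if and only if both $f$ and $\Phi_{P,P^-}f$ have bounded support.
\item Every Bernstein component of $\calS(\oX_P)$ is a finitely generated $G\x M$-module. The $K_0\x M(\calO)$-invariants form a free module over the spherical Hecke algebra of $M$, with basis $f_P$. If $\psi$ has conductor $\calO$, then $\Phi_{P,Q}f_P=f_Q$.
\end{enumerate}
\end{Thm}

\subsection{Howe duality}
For a smooth representation $\pi$ of $M$ put
$$\Theta(\pi)=\calS(\oX_P)\ten_{\calH(M)}\pi .$$
By Theorem \ref{main}(2) this functor, unlike $i_P$, does not depend on $P$.

Irreducible representations of $G$ are the Langlands quotients of the standard modules $\oDel^G(\grm)$, where $\grm$ is a multisegment. Standard modules $\oDel^M(\grm)$ of $M$ are indexed by $r$-tuples of multisegments, and for such a tuple we write $\oDel^G(\grm)$ for the standard module attached to the union. If $\pi_1\ten\dots\ten\pi_r$ is the Langlands quotient of $\oDel^M(\grm)$, then that of $\oDel^G(\grm)$ is the {\em isobaric sum} $\pi_1\boxplus\dots\boxplus\pi_r$. Its Langlands parameter is the direct sum of the parameters of the $\pi_i$.

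\begin{Thm}\label{howe}
\begin{enumerate}
\item We have $\Theta(\oDel^M(\grm))\simeq\oDel^G(\grm)$, and the higher derived functors of $\Theta$ vanish on $\oDel^M(\grm)$.
\item For every irreducible $\pi=\pi_1\ten\dots\ten\pi_r$, the representation $\Theta(\pi)$ is non-zero and has a unique maximal submodule. The quotient by it is $\pi_1\boxplus\dots\boxplus\pi_r$.
\end{enumerate}
\end{Thm}

Thus $\calS(\oX_P)$ realizes Langlands functoriality for the embedding of the dual group of $M$ into that of $G$.

\subsection{Poisson summation}
Let $k$ be a global function field, $\bbA$ its ring of ad\`eles and $\psi$ a non-trivial character of $\bbA/k$. Let $\calS(\oX_P(\bbA))$ be the restricted tensor product of the local Schwartz spaces with respect to the basic functions. By Theorem \ref{main} the operators $\Phi_{P,Q}$ are defined on it.

\begin{Thm}\label{poisson}
Let $f=\ten f_v\in\calS(\oX_P(\bbA))$. Assume that $f_{v_1}$ has compact support in $X_P$ at some place $v_1$, and that $\Phi_{P,Q}f_{v_2}$ has compact support in $X_Q$ at some place $v_2$. Then
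$$\sum_{x\in X_P(k)}f(x)=\sum_{x\in X_Q(k)}(\Phi_{P,Q}f)(x).$$
\end{Thm}

Both sums are finite. No cuspidality assumption is made. The two local conditions are the usual ones which remove the boundary terms.

\subsection{Examples}\label{examples}
For $P=G$ we get the Hecke algebra of $G$. The $M$-cuspidal part of $\calS(\oX_P)$ is that of $\calS'(X_P)$ (Corollary \ref{cusp}), so for a Borel subgroup we get the space of \cite{BK1}.

Let $M=GL_{n-1}\x GL_1$. Then $\oX_P=\mathrm{Mat}_{n\x(n-1)}(F)\x F^\x$, and $\Phi_{P,P^-}$ is the usual Fourier transform up to normalization. By Theorem \ref{main}(3), $\calS(\oX_P)$ is the usual Schwartz space. Theorem \ref{howe}(2) becomes the theorem of M\'\i nguez \cite{Mi} for the dual pair $(GL_n,GL_{n-1})$.

In this example take $n=3$ and $\pi=(\nu\x\nu^{-1})\ten 1$. The trivial representation is a quotient of $\Theta(\pi)$, but not of $i_P(\pi)$ or $i_{P^-}(\pi)$. Hence $\calS'(X_P)\neq\calS(\oX_P)$. The spaces $\calS'$ are then not local, since otherwise they would be stable under the Heisenberg group.

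\subsection{Related work}
Schwartz spaces and summation formulas on the smaller varieties $G/[P,P]$ are studied in \cite{BK3}, \cite{GL} and \cite{GHL}, and their locality is the subject of \cite{Hs}. For reductive monoids see \cite{La2} and \cite{HY}, and for a family of affine $\Psi$-bundles see \cite{GGH}. For $G/U_P$ itself, analogues of the operators $\Phi_{P,Q}$ on cotangent bundles appear in \cite{Ga} and \cite{GS}.

The use of Whittaker models in this circle of questions is not new. They characterize the Fourier transforms on $G/U$ in \cite{GuK}, and they play a similar role in \cite{GK}, \cite{Ga} and \cite{BBFK}. Lattices cut out by integrality of Whittaker functions, as in Lemma \ref{lattice}, are familiar from \cite{EH}. The proof of Theorem \ref{poisson} deduces the summation formula from the functional equation of Eisenstein series, as is done in \cite{BK3} and \cite{GL}.

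Our results are limited to general linear groups and to non-archimedean fields, and we do not describe the boundary terms of the summation formula. These points are discussed in \S\ref{questions}.

\section{Whittaker functionals and the Bernstein centre}

\subsection{The centre}
Until the end of \S\ref{sechowe} we fix a Bernstein component of $M$ and replace every smooth right $M$-module by this component. This is harmless: a smooth function has finitely many non-zero components, and they are obtained from it by convolution with elements of $\calH(M)$. A superscript $K$ denotes invariants under a small open compact subgroup of $G\x M$.

Let $\calZ$ be the centre of the component \cite{BD}. A point of $\Spec\calZ$ is a cuspidal support $(\rho_1,\dots,\rho_t)$, where $\rho_a$ is a cuspidal representation of $GL_{m_a}(F)$ and each index $a$ belongs to one of the blocks of $M$. We have $\calZ=\CC[z_1^{\pm1},\dots,z_t^{\pm1}]^W$ with $W$ a product of symmetric groups, so $\calZ$ is a regular factorial domain. If $\rho_a$ and $\rho_b$ are unramified twists of each other, then
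$$L(s,\rho_a\x\rho_b^\vee)^{-1}=1-q^{-sd_a}z_a/z_b,$$
where $d_a$ is the number of unramified characters fixing $\rho_a$. Otherwise this factor is $1$. It vanishes exactly when $\rho_b\simeq\nu^s\rho_a$. We call $a$ and $b$ {\em linked} if $\rho_b\simeq\nu^{\pm1}\rho_a$.

Write $a<_Pb$ if the block of $a$ precedes the block of $b$ in $P$. Define two elements of $\calZ$:
$$D_P=\prod_{a<_Pb}L(1,\rho_a\x\rho_b^\vee)^{-1},\qquad
E_P=\prod_{a<_Pb}\ \prod_{s=-1,0,1}L(s,\rho_a\x\rho_b^\vee)^{-1}.$$
Up to a unit $E_P$ does not depend on $P$, and we often write $E$ for it.

Let $N_M=N\cap M$ and let $\Gamma=\calH(M)_{N_M,\psi}$ be the Gelfand--Graev module. It is a right $M$-module, and $\Gamma\ten_{\calH(M)}\tau=\tau_{N_M,\psi}$. Similarly $\calS_c(X_P)\ten_{\calH(M)}\tau=i_P(\tau)$. We shall use the following known facts.

\begin{Claim}\label{known}
\begin{enumerate}
\item The $M$-module $\Gamma$ is finitely generated and projective, and $\End_M\Gamma=\calZ$. The $\calZ$-modules $\Gamma^K$ and $\calS_c(X_P)^K$ are finitely generated and projective.
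\item Integration over the open Bruhat cell, represented by a block permutation matrix, gives an isomorphism of $M$-modules
$$\Wh:\calS_c(X_P)_{N,\psi}\to\Gamma .$$
It is compatible with induction in stages.
\item A standard module of $G$ has no non-zero degenerate submodule.
\item Let $x\in\Spec\calZ$ and $E(x)\neq0$. Then $i_P$ is a bijection between the irreducible representations of $M$ with cuspidal support $x$ and those of $G$ with the corresponding support. For such $\tau$, the only constituent of $r_Qi_P(\tau)$ with support $x$ is $\tau$, and it occurs once.
\end{enumerate}
\end{Claim}

For finite generation of $\Gamma$ and for its endomorphisms see \cite{BH}; it is flat, hence projective. The last assertion of (1) holds because the invariants in Bernstein's projective generator are free over a Laurent polynomial ring which is finite and flat over $\calZ$. Part (2) is Rodier's theorem, a case of the geometric lemma \cite{BZ2}. Part (3) is the main result of \cite{JS}; here a standard module is a product of essentially square integrable representations with weakly decreasing exponents. Part (4) follows from \cite[\S8]{Z} and the geometric lemma.

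The fibre of $\calS_c(X_P)$ at a point $x$ has a filtration by the modules $i_P(\tau)$, with $\tau$ irreducible of support $x$. At a general point these are irreducible and generic. Together with Claim \ref{known}(1) this gives
\begin{equation}\label{nodeg}
\text{if $f\in\calS_c(X_P)$ and $\Wh(gf)=0$ for all $g\in G$, then $f=0$.}
\end{equation}

\begin{Lem}\label{lattice}
Let $B$ be a local $\CC$-algebra which is a domain, with residue field $\CC$. Let $V$ be a smooth $B[G]$-module whose invariants under open compact subgroups are free of finite rank, and let $\Wh:V_{N,\psi}\to B$ be an isomorphism. Assume that the closed fibre of $V$ is a standard module. If $\phi\in V\ten\operatorname{Frac}B$ and $\Wh(g\phi)\in B$ for all $g$, then $\phi\in V$.
\end{Lem}
\begin{proof}
Let $K$ fix $\phi$. By Claim \ref{known}(3) the functionals $\Wh\circ g$ span the dual of the closed fibre of $V^K$. By Nakayama's lemma they span $\Hom_B(V^K,B)$.
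\end{proof}

\begin{Lem}\label{jacquet}
Let $R=LU_R$ be a parabolic subgroup and let $V$ be a degenerate smooth $G$-module. Then every element of $r_R(V)_{N_L,\psi}$ is killed by a power of $E_R$.
\end{Lem}
\begin{proof}
We may assume that $V$ is finitely generated. Then $Y=r_R(V)_{N_L,\psi}$ is finitely generated over the centre of $L$. Suppose that a point $x$ with $E_R(x)\neq0$ lies in its support. Then the fibre $\tau$ of $r_R(V)$ at $x$ has finite length and has a generic constituent. The map $r_R(V)\to\tau$ factors through the Jacquet module of the image of $V$ in $i_R(\tau)$. Hence some irreducible subquotient $\pi$ of $V$ has a generic constituent of support $x$ in its Jacquet module. By Claim \ref{known}(4), $\pi$ is induced from that constituent. So $\pi$ is generic, a contradiction.
\end{proof}

\section{Intertwining operators and an algebraic model}\label{inter}

\begin{Prop}\label{phi}
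There is a unique isomorphism of $G\x M$-modules
$$\Phi_{P,Q}:\calS_c(X_P)[E^{-1}]\to\calS_c(X_Q)[E^{-1}]$$
such that $\Wh\circ\Phi_{P,Q}=\Wh$. We have $\Phi_{Q,R}\Phi_{P,Q}=\Phi_{P,R}$.
\end{Prop}
\begin{proof}
Let $E$ be invertible on $\tau$. The geometric lemma exhibits $\tau$ as a subquotient of $r_Qi_P(\tau)$. The centre of $M$ acts on $r_Qi_P(\tau)$ in two ways, directly and through $\tau$. By Claim \ref{known}(4) the support of this subquotient for the joint action is disjoint from the supports of the others. So it is functorially a direct summand. By adjunction we get the standard intertwining operator $J:i_P(\tau)\to i_Q(\tau)$.

For irreducible $\tau$ this is a non-zero map between irreducible modules. Hence $J$ is an isomorphism for $\tau$ of finite length, and by Claim \ref{known}(1) also for $\tau=\calH(M)[E^{-1}]$. On $\Gamma[E^{-1}]$ it induces multiplication by a unit $c$ of $\calZ[E^{-1}]$, and we put $\Phi_{P,Q}=c^{-1}J$. Uniqueness follows from \eqref{nodeg} and implies the last assertion.
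\end{proof}

The function $c^{-1}$ is the local coefficient. By \cite[\S3.1]{Sh} the operator $\Phi_{P,Q}:i_P(\tau)\to i_Q(\tau)$ is unitary when $\tau$ is irreducible, tempered and $E(\tau)\neq0$. By the Plancherel theorem for $M$ \cite{W} these operators define the unitary operator on $L^2(X_P)$ mentioned in the introduction.

\begin{Rem}\label{shuffle}
Let $L\subset M$ be a smaller block diagonal subgroup and let $R\subset M$ be a parabolic subgroup with Levi subgroup $L$. We call $Q'\in\Ass(L)$ a {\em shuffle} of $R$ if $Q'\cap M=R$. For instance $RU_P$ is a shuffle. Any two shuffles are joined by a chain of transpositions of adjacent blocks of $L$ lying in different blocks of $M$. We apply Proposition \ref{phi} to each such pair of blocks, induce, and compose. This gives isomorphisms $\Phi_{Q',Q''}:i_{Q'}(\sigma)\to i_{Q''}(\sigma)$ which preserve Whittaker functionals. They are defined as soon as the factors of $E$ belonging to the transposed pairs are invertible on $\sigma$.
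\end{Rem}

\begin{Def}
Put
$$\Salg_P=\{f\in\calS_c(X_P)[E^{-1}]\ :\ \Wh(gf)\in\Gamma\text{ for all }g\in G\}.$$
\end{Def}

It is clear that
\begin{equation}\label{alginv}
\Phi_{P,Q}\,\Salg_P=\Salg_Q .
\end{equation}
Fix $K$. Since $\calZ$ is noetherian, finitely many of the maps $\Wh\circ g$ on $\calS_c(X_P)^K$ span all of them over $\calZ$. By \eqref{nodeg} they give an injection
\begin{equation}\label{T}
T:\calS_c(X_P)^K\to(\Gamma^K)^{\oplus l},
\end{equation}
and $(\Salg_P)^K$ is the preimage of $(\Gamma^K)^{\oplus l}$ in $\calS_c(X_P)^K[E^{-1}]$. Hence $(\Salg_P)^K$ is finitely generated over $\calZ$, and its definition commutes with flat base change. Since $\Salg_P$ lies in one Bernstein component of $G\x M$, it is a finitely generated $G\x M$-module.

\begin{Lem}\label{poles}
Let $p\in\calZ$ be a prime element and let $h\in\calS_c(X_P)$ be not divisible by $p$. Assume that $\Wh(gh)\in p\Gamma$ for all $g$. Then either $p$ divides $D_P$, or $p=0$ is the condition that two indices in the same block are linked. In particular $\Salg_P\subset\calS_c(X_P)[D_P^{-1}]$.
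\end{Lem}
\begin{proof}
Let $x$ be a general point of the divisor $p=0$. The image of $h$ in the fibre at $x$ is non-zero and generates a degenerate module. So $i_P(\tau)$ has a non-zero degenerate submodule for some irreducible $\tau$ of support $x$. Hence $x$ contains a linked pair, and since $x$ is general there is only one such pair.

Suppose that it is a pair $a<_Pb$. Then $\tau$ is fully induced from its cuspidal support. If $\rho_a\simeq\nu\rho_b$, then $i_P(\tau)$ is isomorphic to a standard module, which contradicts Claim \ref{known}(3). So $\rho_b\simeq\nu\rho_a$, and $p$ divides $D_P$. The last assertion follows because the primes of the second kind do not divide $E$.
\end{proof}

\section{Functions of bounded support}

\subsection{Coordinates}\label{coord}
After conjugation we may assume that $P$ is block upper triangular. Put $V_k=\Lambda^kF^n$ and $V_k^0=V_k^{U_P}$. If $k$ lies in the $i$-th block, then $V_k^0$ is spanned by the vectors $e_S$ for which $S$ contains the first $i-1$ blocks and is contained in the first $i$ blocks. For $x=gU_P$ let $x_k$ be the restriction of $g$ to $V_k^0$. The matrix entries of the $x_k$, together with $\det^{-1}$, generate the ring of regular functions on $G/U_P$ (see \cite{AT}, \cite{Gr}). Thus $\oX_P$ is the closure of $X_P$ in
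$$\prod_{k=1}^{n-1}\Hom(V_k^0,V_k)\x F^\x .$$
The reader may take this as the definition. Let $\calB$ be the space of smooth functions of bounded support.

\subsection{Laurent series}
For $\kappa\in K_0$ and $m=(m_1,\dots,m_r)\in M$ put
$$\deg(\kappa mU_P)=\deg m=\sum_{i=1}^{r-1}\val(\det m_1\cdots\det m_i).$$
On a bounded set each summand is bounded below. So $\deg$ is bounded below there, and its level sets are relatively compact in $X_P$.

The degree defines gradings on $\calZ$, $\Gamma$ and $\calS_c(X_P)$. Let $\widehat\calZ$, $\widehat\Gamma$ and $\hS$ be the spaces of series $\sum_{d\geq d_0}f_d$ with $f_d$ homogeneous of degree $d$ and invariant under a common $K$. Then $\hS$ is a $G\x M$-stable space of functions on $X_P$ containing $\calB$, and
$$\hS^K=\calS_c(X_P)^K\ten_\calZ\widehat\calZ .$$
So $\hS$ has no $\calZ$-torsion, and $\Wh$ extends to an $(N,\psi)$-equivariant map $\hS\to\widehat\Gamma$.

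Both $D_P$ and $E_P$ are equal to $1$ plus terms of positive degree. Hence they are invertible in $\widehat\calZ$, and we can regard $\Salg_P$ as a subspace of $\hS$. To estimate supports we use the theory of types \cite[\S5.6]{BuK1}, \cite{BuK2}.

\begin{Claim}\label{types}
There is an idempotent $e$ generating our component of $\calH(M)$ as a two-sided ideal, such that $e\calH(M)e$ is a matrix algebra over an affine Hecke algebra of the group $\ZZ^t\rtimes W$. The variables $z_a$ correspond, up to scalars, to the Bernstein generators. For $w\in W\mu W$ with $\mu\in\ZZ^t$, the basis element $T_w$ is supported in $C\varpi^\mu C$. Here $C$ is a fixed compact set and $\varpi^\mu=\operatorname{diag}(\varpi_a^{\mu_a})$, where $\varpi_a\in GL_{m_a}(F)$ is a uniformizer of a field extension of $F$ with $\val\det\varpi_a=d_a$.
\end{Claim}

\begin{Lem}\label{bounded}
We have $\calS_c(X_P)[D_P^{-1}]\subset\calB$.
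\end{Lem}
\begin{proof}
Let $\Omega\subset\mathbb{R}^t$ be the convex cone spanned by the vectors $\epsilon_a-\epsilon_b$, where $a<_Pb$ and $\rho_a,\rho_b$ are twists of each other. It is $W$-invariant. Every homogeneous term $z$ of the series $D_P^{-j}$ involves only monomials $z^\lambda$ with $\lambda\in\Omega$. In an affine Hecke algebra the central element attached to an orbit $W\lambda$ is a combination of the $T_w$ with $w\in W\mu W$ and $\mu$ in the convex hull of $W\lambda$. So $ze$ is supported in $\bigcup_{\mu\in\Omega}C\varpi^\mu C$.

Every $h\in\calS_c(X_P)$ is a finite sum of elements $h'*e*b$ with $h'\in\calS_c(X_P)$ and $b\in\calH(M)$. It is therefore enough to show that the points $\varpi^\mu U_P$, $\mu\in\Omega$, form a bounded set.

Up to a factor in a fixed compact set, $\varpi_a^{\mu_a}$ is a scalar matrix of valuation $\lfloor\mu_ad_a/m_a\rfloor$. The resulting diagonal matrix multiplies $e_S\in V_k^0$ by an element of valuation
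$$\sum_a s_ad_a\mu_a+O(1),$$
where $s_a\in[0,1]$ is the proportion of the coordinates of $GL_{m_a}$ which lie in $S$. If $a<_Pb$ and $s_b>0$, then $s_a=1$. So this linear form is non-negative on $\Omega$. For $k=n$ it vanishes on $\Omega$.
\end{proof}

\begin{Prop}\label{equal}
For $f\in\calB$ the following conditions are equivalent:
\begin{enumerate}
\item $f\in\calS(\oX_P)$;
\item $\Wh(gf)\in\Gamma$ for all $g\in G$;
\item $f\in\Salg_P$.
\end{enumerate}
Moreover $\calS(\oX_P)=\Salg_P$.
\end{Prop}
\begin{proof}
Assume (1). The average of $gf$ against $\psi^{-1}$ over a large compact subgroup of $N$ lies in $\calS_c(X_P)$. This gives (2).

Assume (2), and let $K$ fix $f$. Since the map \eqref{T} is injective, there are a $\calZ$-linear map $T'$ and a non-zero $z\in\calZ$ with $T'T=z$. Then $h=zf=T'(Tf)$ lies in $\calS_c(X_P)$. After cancelling, we may assume that no prime factor $p$ of $z$ divides $h$. Lemma \ref{poles} applies to each $p$. A prime of the second kind in that lemma is homogeneous, since its divisor is stable under twisting by unramified characters of $M$. For a homogeneous $p$ we would have $h\in p\hS\cap\calS_c(X_P)=p\calS_c(X_P)$, which is excluded. So $z$ divides a power of $D_P$, and (3) follows.

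Finally, $\Salg_P\subset\calB$ by Lemmas \ref{poles} and \ref{bounded}. By exactness of twisted coinvariants we have $(\Salg_P)_{N,\psi}=\Gamma$, so $\Salg_P/\calS_c(X_P)$ is degenerate. Hence $\Salg_P\subset\calS(\oX_P)$.
\end{proof}

\section{Locality}

\subsection{Germs}
Put $\partial=\oX_P\setminus X_P$. The space $\calB$ is local, so it is the space of compactly supported sections of a $G\x M$-equivariant sheaf on $\oX_P$. Let $\calB_y$ be its stalk at $y$. By a {\em Whittaker datum} we mean a maximal unipotent subgroup together with a generic character. We shall show that the condition in Definition \ref{def} can be checked point by point.

\begin{Prop}\label{germ}
Let $f\in\calS(\oX_P)$, let $y\in\partial$ and let $(N_1,\psi_1)$ be a Whittaker datum of $G$. Let $N_{1,y}$ be the stabilizer of $y$ in $N_1$. Then the image of $f$ in $(\calB_y)_{N_{1,y},\psi_1}$ is zero.
\end{Prop}

\subsection{Proposition \ref{germ} implies Theorem \ref{main}(1)}
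Let $\calS^+$ be the span of the products of elements of $\calS(\oX_P)$ with locally constant functions on $\oX_P$. Here we take all Bernstein components together. Then $\calS^+/\calS_c(X_P)$ is the space of compactly supported sections of an equivariant sheaf on $\partial$. Its stalk at $y$ is the image of $\calS(\oX_P)$ in $\calB_y$.

By Proposition \ref{germ} and exactness, this stalk has zero $(N_y,\psi)$-coinvariants. So no $N$-orbit carries a non-zero $(N,\psi)$-equivariant distribution. The action of $N$ is algebraic, and the localization principle \cite[\S6]{BZ1} shows that $\calS^+/\calS_c(X_P)$ is degenerate. Hence $\calS^+=\calS(\oX_P)$. \qed

\subsection{A slice at $y$}
It remains to prove Proposition \ref{germ}. Its statement is invariant under $G\x M$. By the Iwasawa and Cartan decompositions we may assume that $y$ is a limit of diagonal matrices $t$ such that $|t_a|$ is weakly decreasing inside each block. Let $p_k$ denote the upper left $k\x k$ minor. The operator norm of $t$ on $V_k^0$ is $|p_k(t)|$. Put
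$$I=\{k\ :\ y_k=0\}=\{k\ :\ p_k(t)\to0\}.$$
This set is non-empty because $y\in\partial$.

Call $k\notin I$, $0<k<n$, a {\em cut} if it is adjacent to an element of $I$ or is the last index of a block of $M$. Let $R=LU_R$ be the block upper triangular parabolic subgroup defined by the cuts. The indices strictly between two consecutive cuts, counting $0$ and $n$ as cuts, either all lie in $I$ or all lie outside $I$. Accordingly $L=L'\x L''$, where $L'$ is the product of the blocks of size at least $2$ of the first kind. We have $L''\subset M$. Put $G'=[L',L']$.

If a cut $k$ is not the end of a block of $M$, then
$$t_{k+1}/t_k=p_{k+1}(t)p_{k-1}(t)/p_k(t)^2\to0 .$$
This has two consequences. First, for every cut $k$ the map $y_k$ kills all basis vectors except $e_{\{1,\dots,k\}}$. Second, for $k$ inside a block of $L''$, the map $y_k$ kills $e_S$ unless $S$ consists of all earlier blocks of $L$ and a subset of this block. It follows that $G'$ fixes $y$. Also, the point $ly$ determines the minors $p_k(l)$ at the cuts and the $L''$-component of $l\in L$.

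\begin{Lem}\label{trivial}
The group $U_R$ fixes $y$ and acts trivially on $\calB_y$.
\end{Lem}
\begin{proof}
Let $X^L$ be the image of $L$ in $X_P$. Near $y$ the minors $p_k$ at the cuts do not vanish. So a point $x\in X_P$ near $y$ is uniquely of the form $u^-lu$ with $u^-\in U_{R^-}$, $l\in X^L$ and $u\in U_R\cap M$. The element $u^-$ is determined by the columns of the $x_k$ indexed by $\{1,\dots,k\}$, for $k$ a cut, and $u$ is determined by the corresponding rows. Hence $u^-\to1$, $u\to1$ and $l\to y$ as $x\to y$. Therefore the germ of a smooth function at $y$ is determined by the germ of its restriction to $X^L$.

Let $l\in X^L$ tend to $y$. Represent it by $\kappa_1t'\kappa_2$, with $\kappa_1\in L\cap K_0$, $\kappa_2\in L\cap M\cap K_0$ and $t'$ diagonal. Let $a\leq k<b$ lie in one block of $M$, with $k$ a cut. The form of $y_k$ shows that $t'_b/t'_a\to0$. So for fixed $u\in U_R$ the image $u_l$ of $l^{-1}ul$ in $U_R/(U_R\cap U_P)=U_R\cap M$ tends to $1$. Since $ul=lu_l$ in $X_P$, we get $uy=y$, and $f(ul)=f(l)$ for smooth $f$ and $l$ near $y$.
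\end{proof}

\begin{Lem}\label{stalk}
For every Whittaker datum $(N',\psi')$ of $G'$, the image of $\calS(\oX_P)$ in $(\calB_y)_{N',\psi'}$ is zero.
\end{Lem}
\begin{proof}
For $f\in\calB$ define a function $f^\sharp:L\to\calB_y$ by $f^\sharp(l)=(l^{-1}f)_y$. Grade $L$ by $\deg_Rl=\sum\val p_k(l)$, the sum being over the cuts. Since $f$ has bounded support, $\deg_R$ is bounded below on the support of $f^\sharp$, and its level sets there are compact modulo $G'$. So
$$f^\sharp=\sum_{d\geq d_0}f_d^\sharp,\qquad f_d^\sharp\in\sigma:=\operatorname{c-Ind}_{G'}^L\calB_y .$$
The map $f\mapsto f^\sharp$ is $L$-equivariant and kills $\calS_c(X_P)$. By Lemma \ref{trivial} it is $U_R$-invariant. Hence on $\calS(\oX_P)$ it factors, up to a twist by $\delta_R^{1/2}$, through the Jacquet module of the degenerate representation $\calS(\oX_P)/\calS_c(X_P)$.

Let $f\in\calS(\oX_P)$, and consider the Laurent series formed by the images of the $f_d^\sharp$ in $\sigma_{N_L,\psi}$. By Lemma \ref{jacquet} it is killed by a power of $E_R$. But $E_R$ is $1$ plus terms of positive degree, and the twist does not change this. So $E_R$ acts injectively on Laurent series, and every $f_d^\sharp$ has zero image in $\sigma_{N_L,\psi}$.

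The span $\sigma^\flat$ of all the $f_d^\sharp$ is $L$-stable, so it is a degenerate $L$-module. Restriction to $L''$ gives an $L''$-equivariant map
$$\sigma^\flat_{N',\psi'}\to C_c^\infty(L'')\ten(\calB_y)_{N',\psi'}.$$
The source is a degenerate $L''$-module. The target has no non-zero degenerate submodule, by \eqref{nodeg} applied to the factors of $L''$ with $P=G$. So the map is zero. Evaluation at $1\in L''$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{germ}]
If $\psi_1$ is non-trivial on $N_1\cap U_R$, the coinvariants vanish by Lemma \ref{trivial}. Suppose that it is trivial there. By the Bruhat decomposition, after conjugating by an element of $U_R$ we may assume that $N_1$ is normalized by a maximal split torus of $L$. This conjugation is harmless by Lemma \ref{trivial}. No simple root of $N_1$ occurs in $U_R$, so $N_1\subset R^-$. Then $N_1\cap G'$ with the restriction of $\psi_1$ is a Whittaker datum of $G'$. This group fixes $y$, and we apply Lemma \ref{stalk}.
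\end{proof}

\section{End of the proof of Theorem \ref{main}}

\subsection{Square integrability}
For $h\in\calS_c(X_P)$ and a representation $\tau$ of $M$, let $\hat h(\tau):\tau\to i_P(\tau)$ be the map $v\mapsto h\ten v$. By the Plancherel theorem for $M$, $\|h\|^2$ is the integral of the squared Hilbert--Schmidt norm of $\hat h(\tau)$ over the tempered dual. In our component this dual is covered by finitely many compact families of finite measure. Each consists of the representations induced from the unitary twists of one square integrable representation.

Let $f=\sum f_d\in\calS(\oX_P)$, and let $\tau_z$ be the twist of $\tau$ by $z^{\deg}$. By Proposition \ref{equal} we have $f=D_P^{-j}h$ with $h\in\calS_c(X_P)$. So for small $|z|$ the series $\sum\hat f_d(\tau)z^d$ converges to
$$D_P(\tau_z)^{-j}\hat h(\tau_z),$$
which is a rational function of $z$ and of the parameter of the family. Its Whittaker functions are regular. If $\tau$ is tempered and $0<|z|\leq1$, then $i_P(\tau_z)$ is a standard module. By Lemma \ref{lattice} our rational function is regular at all these points.

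By compactness and Cauchy's estimates, $\hat f_d(\tau)$ decays exponentially in $d$, uniformly in $\tau$. Hence $f\in L^2(X_P)$, and its Plancherel transform is the above rational function at $z=1$. In particular the unitary and the algebraic operators $\Phi_{P,Q}$ agree on $\calS(\oX_P)$. Now Theorem \ref{main}(2) follows from \eqref{alginv}. So does the ``only if'' part of (3).

\subsection{Functions with bounded Fourier transform}
Let $f\in L^2(X_P)$ be smooth, and assume that $f$ and $f'=\Phi_{P,P^-}f$ have bounded support. Fix $g\in G$. For the grading of $\Gamma$ defined by $P$ we have
$$\Wh(gf)=\sum_{d\geq d_0}\gamma_d,\qquad \Wh(gf')=\sum_{d\leq d_1}\gamma'_d .$$
Indeed, the degrees defined by $P$ and $P^-$ add up to a multiple of $\val\det$, which is bounded on bounded sets.

The map $\Wh\circ g$ on $i_P(\tau_z)^K$ is a Laurent polynomial in $z$. So for almost every tempered $\tau$, the series $\sum\hat\gamma_d(\tau)z^d$ is the Fourier series of the $L^2$-function $z\mapsto\Wh(g\hat f(\tau_z))$ on the unit circle. The same holds for $f'$, and the two functions are equal because $\Phi_{P,P^-}$ preserves $\Wh$. Hence $\gamma_d-\gamma'_d$ vanishes on a Zariski dense subset of $\Spec\calZ$, and so $\gamma_d=\gamma'_d$ for all $d$. Therefore $\Wh(gf)$ is a finite sum. By Proposition \ref{equal}, $f\in\calS(\oX_P)$. This proves (3).

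\subsection{The spherical part}
Finite generation was proved in \S\ref{inter}. The space $\calS(\oX_P)$ does not depend on $\psi$, so we may assume that $\psi$ has conductor $\calO$. The spherical vectors in $\calS_c(X_P)$ form a free $\calZ$-module generated by the characteristic function $h_0$ of $K_0U_P/U_P$, and $f_P=D_P^{-1}h_0$.

By the Casselman--Shalika formula \cite{CS} for $M$, the spherical vectors in $\Gamma$ form a free $\calZ$-module generated by the class $\gamma_0$ of the characteristic function of $M(\calO)$. The same formula for $G$ gives
$$\Wh(gh_0)=D_P\,w(g)\,\gamma_0,$$
where $w(g)\in\calZ$ is the spherical Whittaker function of $G$ with $w(1)=1$. So for $z\in\calZ[E^{-1}]$ the vector $zh_0$ lies in $\Salg_P$ if and only if $zD_P\in\calZ$. Also $\Wh(gf_P)=w(g)\gamma_0$ does not depend on $P$, so $\Phi_{P,Q}f_P=f_Q$. This finishes the proof of Theorem \ref{main}. \qed

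\section{Howe duality}\label{sechowe}

\subsection{Multisegments}
Fix $x\in\Spec\calZ$. Let $A$ be the completion at $x$ of the algebra $e\calH(M)e$ of Claim \ref{types}. In this section we complete all modules at $x$ and regard $M$-modules as $A$-modules. We abbreviate $\calS=\calS(\oX_P)$ and $\calS_c=\calS_c(X_P)$. The description of $\calS$ as $\Salg_P$ survives completion.

Order the cuspidal representations occurring in $x$ so that $\rho<\nu\rho$, one cuspidal line after another. Write a segment as an increasing word. The {\em word} of a multisegment is the concatenation of its segments in decreasing lexicographic order. In this order no segment precedes a later one in the sense of \cite{Z}. So the product of the corresponding essentially square integrable representations is isomorphic to the standard module. The word of an $r$-tuple is the concatenation of the words of its members.

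Let $\grm_1,\dots,\grm_s$ be the $r$-tuples with support $x$, in increasing lexicographic order of their words. We need some universal families.
\begin{itemize}
\item Let $\tB_j$ be the ring of formal unramified twists of the segments of $\grm_j$. It is a power series ring. Let $\tDel_j^M$ and $\tDel_j^G$ be the corresponding deformations of $\oDel^M(\grm_j)$ and $\oDel^G(\grm_j)$.
\item Let $B_j\subset\tB_j$ be the ring of invariants under the permutations of equal segments in the same block. Then $\tB_j$ is free over $B_j$.
\item Let $O$ be the ring of formal unramified twists of all the $\rho_a$. Let $\Pi_j^M$ and $\Pi_j^G$ be the representations of $M$ and $G$ induced from the universal twist of $\ten\rho_a$. The order of the factors is given by the word of $\grm_j$ and by the word of its union, respectively.
\end{itemize}
There are surjections $\Pi_j^M\to\tDel_j^M$ and $\Pi_j^G\to\tDel_j^G$ lying over $O\to\tB_j$.

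The algebra $A$ is Morita equivalent to a completed tensor product of quiver Hecke algebras of type $A$, compatibly with induction (\cite{BuK2}, \cite{BrK}, \cite{Ro}). The results of \cite{KLM} and \cite{BKM} on these algebras translate as follows.

\begin{Claim}\label{cell}
There are two-sided ideals $A=I_0\supset I_1\supset\dots\supset I_s=0$, $(A,B_j)$-bimodules $\Delta_j$ and $(B_j,A)$-bimodules $\Delta'_j$, free of finite rank over $B_j$, with the following properties.
\begin{enumerate}
\item We have $\Delta_j=(A/I_j)e_j$ and $\Delta'_j=e_j(A/I_j)$ for a primitive idempotent $e_j$, and $e_j(A/I_j)e_j=B_j$. Multiplication gives $\Delta_j\ten_{B_j}\Delta'_j\simeq I_{j-1}/I_j$.
\item We have $\Delta_j\ten_{B_j}\tB_j\simeq\tDel_j^M$.
\item The complex $\Delta'_j\ten^L_A\oDel^M(\grm_k)$ is $\CC$ for $j=k$ and is $0$ otherwise.
\item The module $\Pi_j^M$ is projective, and $I_{j-1}\Pi_j^M=\Pi_j^M$.
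\end{enumerate}
\end{Claim}

Part (4) holds because $I_{j-1}$ is generated by the idempotents of the words of $\grm_j,\dots,\grm_s$. Note that the image of $E$ in the domain $B_j$ is not zero. Put
$$\Lambda_j=\{\phi\in i_P(\Delta_j)[E^{-1}]\ :\ \Wh(g\phi)\in\Gamma\ten_A\Delta_j\text{ for all }g\}.$$

\begin{Lem}\label{Lambda}
We have $\Lambda_j\ten_{B_j}\tB_j\simeq\tDel_j^G$. The natural map $\calS I_{j-1}\ten_A\Delta_j\to\Lambda_j$ is surjective.
\end{Lem}
\begin{proof}
Since $\Pi_j^M$ is projective,
$$\calS\ten_A\Pi_j^M=\{\phi\in i_P(\Pi_j^M)[E^{-1}]\ :\ \Wh(g\phi)\in O\text{ for all }g\}.$$
The modules $\Pi_j^G$ and $i_P(\Pi_j^M)$ are induced from two shuffles of the same parabolic subgroup of $M$. So the operator of Remark \ref{shuffle} maps $\Pi_j^G$ into $\calS\ten_A\Pi_j^M$. Consider the composition
\begin{equation}\label{comp}
\Pi_j^G\to\calS\ten_A\Pi_j^M\to\calS\ten_A\tDel_j^M\to\Lambda_j\ten_{B_j}\tB_j .
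\end{equation}
On Whittaker functions it acts by the homomorphism $O\to\tB_j$, and so does the surjection $\Pi_j^G\to\tDel_j^G$. Vectors in either target are determined by their Whittaker functions, since both families are generically irreducible. Hence \eqref{comp} factors through an injection
$$\tDel_j^G\to\Lambda_j\ten_{B_j}\tB_j .$$
It is an isomorphism over the fraction field, as the ranks of the invariants are equal. By Lemma \ref{lattice}, applied to $\tDel_j^G$, it is an isomorphism.

In particular \eqref{comp} is surjective. By Claim \ref{cell}(4) the module $\calS I_{j-1}\ten_A\Pi_j^M$ maps onto $\calS\ten_A\Pi_j^M$. This proves the second assertion after the faithfully flat extension $B_j\to\tB_j$.
\end{proof}

So $\Lambda_j$ is flat over $B_j$, with closed fibre $\oDel^G(\grm_j)$.

\begin{Prop}\label{filt}
The $G\x M$-module $\calS$ has a filtration with successive quotients $\Lambda_j\ten_{B_j}\Delta'_j$, $j=1,\dots,s$.
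\end{Prop}
\begin{proof}
Put $\calS_j=\calS\cap\calS_cI_j[E^{-1}]$. The right $A$-modules $\calS_c$ and $\Gamma$ are flat, so
$$\calS_cI_{j-1}/\calS_cI_j=i_P(\Delta_j)\ten_{B_j}\Delta'_j,\qquad
\Gamma I_{j-1}/\Gamma I_j=(\Gamma\ten_A\Delta_j)\ten_{B_j}\Delta'_j .$$
These quotients have no $E$-torsion. Hence $\Gamma\cap\Gamma I_{j-1}[E^{-1}]=\Gamma I_{j-1}$, and $\Wh(gf)\in\Gamma I_{j-1}$ for all $f\in\calS_{j-1}$. Since $\Delta'_j$ is free over $B_j$, it follows that $Y=\calS_{j-1}/\calS_j$ is a submodule of $\Lambda_j\ten_{B_j}\Delta'_j$.

Let $L'_j$ be the simple head of $\Delta'_j$. The quotient of $\Lambda_j\ten_{B_j}\Delta'_j$ by the radical of $A$ is $\oDel^G(\grm_j)\ten L'_j$. The image of $Y$ in it has the form $Y_0\ten L'_j$. Now $\calS I_{j-1}\subset\calS_{j-1}$, so by Lemma \ref{Lambda} the map
$$Y\ten_A\Delta_j\to\Lambda_j\ten_{B_j}\Delta'_j\ten_A\Delta_j=\Lambda_j$$
is surjective. Hence $Y_0=\oDel^G(\grm_j)$. Nakayama's lemma for $A$, applied to the invariants of each open compact subgroup of $G$, gives $Y=\Lambda_j\ten_{B_j}\Delta'_j$.
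\end{proof}

\subsection{Proof of Theorem \ref{howe}}
Part (1) follows from Proposition \ref{filt} and Claim \ref{cell}(3).

Let $\pi$ be the Langlands quotient of $\oDel^M(\grm)$, and let $Y$ be the kernel of the quotient map. By (1) there is an exact sequence
$$\Theta(Y)\to\oDel^G(\grm)\to\Theta(\pi)\to0 .$$
It remains to show that the first map is not surjective.

Recall from \cite[\S7]{Z} the elementary operation which replaces two linked segments by their union and intersection. Each constituent of $Y$ is the Langlands quotient of some $\oDel^M(\grm')$, where $\grm'$ is obtained from $\grm$ by at least one elementary operation. So each constituent of $\Theta(Y)$ occurs in such an $\oDel^G(\grm')$. Its multisegment is then obtained from the union of $\grm$ by at least one elementary operation, and is different from it. Thus the Langlands quotient of $\oDel^G(\grm)$ does not occur in $\Theta(Y)$. \qed

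\begin{Cor}\label{cusp}
The $M$-cuspidal parts of $\calS(\oX_P)$ and $\calS'(X_P)$ are equal.
\end{Cor}
\begin{proof}
We have $\calS'(X_P)\subset\calS(\oX_P)$ by Theorem \ref{main}(2), and equality can be checked after completion at each $x$. In the cuspidal case $s=1$, the module $\Pi_1^M=\Delta_1$ is a projective generator, and $\Pi_1^G=i_Q(\Pi_1^M)$ for some $Q\in\Ass(M)$. Surjectivity of \eqref{comp} says that $\Phi_{Q,P}\calS_c(X_Q)$ is the whole completion.
\end{proof}

\section{The Poisson summation formula}

In this section we prove Theorem \ref{poisson}. Automorphic functions are taken to be right invariant under rational points.

\subsection{Unfolding}
The basic function is supported on the integral points of $\oX_P$. So
$$\theta_P(m)=\delta_P(m)^{1/2}\sum_{x\in X_P(k)}f(xm)$$
is a finite sum, and it defines a smooth function on $M(k)\backslash M(\bbA)$. Define $\theta_Q$ in the same way from $\Phi_{P,Q}f$. We shall show that $\theta_P=\theta_Q$.

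Over a function field, a smooth function is zero if it is orthogonal to all pseudo-Eisenstein series built from cusp forms \cite[II.1]{MW2}. So fix a parabolic subgroup $R\subset M$ with Levi subgroup $L$, and a unitary cuspidal automorphic representation $\sigma=\ten\sigma_a$ of $L(\bbA)$. Its local components are tempered \cite{La1}. Put $\sigma_\lambda=\ten\nu^{\lambda_a}\sigma_a$. Let $\phi_\lambda$ be a factorizable section of $i_R(\sigma_\lambda)$ which is a Laurent polynomial on the torus of parameters $\lambda$. Let $\phi$ be the associated pseudo-Eisenstein series on $M$.

Choose a finite set of places $S\ni v_1,v_2$ outside of which all data are unramified. Put $P_1=RU_P$ and $Q_1=RU_Q$. For every shuffle $Q'$ of $R$ define a rational section of $i_{Q'}(\sigma_\lambda)$ by
$$F^{Q'}=\prod_{a,b}L^S(1+\lambda_a-\lambda_b,\sigma_a\x\sigma_b^\vee)\cdot\bigotimes_{v\in S}F_v^{Q'}\ten\bigotimes_{v\notin S}F_v^0 .$$
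The product is over the pairs in different blocks of $M$ with $a$ before $b$ in $Q'$. The vector $F_v^0$ is the normalized spherical vector, and
$$F_v^{Q'}=\Phi_{P_1,Q'}(f_v\ten\phi_{\lambda,v}).$$

The homogeneous components of $f$ for the global degree have compact support in $X_P(\bbA)$. The sum of their products with $\phi_\lambda$ is the power series expansion of $F^{P_1}$. It converges when $\operatorname{Re}\lambda$ is deep in the chamber of $P_1$. So the usual unfolding gives
\begin{equation}\label{unfold}
\int_{M(k)\backslash M(\bbA)}\theta_P(m)\phi(m^{-1})\,dm=\int_{\operatorname{Re}\lambda=\eta_P}\Eis(F^{P_1})(1)\,d\lambda
\end{equation}
for any $\eta_P$ deep in that chamber. The same formula holds for $\theta_Q$, with $F^{Q_1}$ and a point $\eta_Q$ deep in the chamber of $Q_1$.

\subsection{The integrands agree}
The rational function $\Eis(F^{Q'})$ does not depend on $Q'$. Indeed, for very general $\lambda$ the representation $i_{Q'}(\sigma_\lambda)$ is irreducible. By the functional equation all these series then lie in one irreducible generic space of automorphic forms. By \cite{Sh} and \cite{CS}, the Whittaker function of $\Eis(F^{Q'})$ is the product of the local Whittaker functions of the $F_v^{Q'}$ for $v\in S$, the normalized spherical Whittaker functions for $v\notin S$, and
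$$\prod L^S(1+\lambda_a-\lambda_b,\sigma_a\x\sigma_b^\vee)^{-1}.$$
The last product is over the pairs in the same block of $M$ with $a$ before $b$ in $R$. None of these factors depends on $Q'$. We denote the common value by $\Eis(\lambda)$.

\subsection{Moving the contour}
Choose $\eta_P$ and $\eta_Q$ in general position and multiply both by a large number. Then at every point $\eta$ of the segment $[\eta_P,\eta_Q]$ all the numbers $|\eta_a-\eta_b|$, except at most one, exceed a given large constant. The segment meets only chambers of shuffles. The contours in \eqref{unfold} are compact, so it is enough to prove the following.

\begin{Lem}
The function $\Eis(\lambda)$ is regular when $\operatorname{Re}\lambda\in[\eta_P,\eta_Q]$.
\end{Lem}
\begin{proof}
Since $f_v\in\calS(\oX_P)$, the Whittaker functions of $F_v^{Q'}$ are Laurent polynomials. As $\sigma_v$ is tempered, Lemma \ref{lattice} shows that $F_v^{Q'}$ is regular on the closed chamber of $Q'$. This settles the points at which all the differences are large.

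Let $(a,b)$ be the exceptional pair, with $a$ before $b$ in $P_1$. Then $b$ is before $a$ in $Q_1$. Put $s=\lambda_a-\lambda_b$. Let $Q'$ and $Q''$ be the two adjacent shuffles, on the sides $\operatorname{Re}s>0$ and $\operatorname{Re}s<0$. We treat the region $\operatorname{Re}s\geq0$ using the place $v_2$. The other region is treated in the same way using $v_1$.

In this region $\Eis(F^{Q'})$ is a convergent series induced from the Eisenstein series of $\nu^{\lambda_a}\sigma_a\x\nu^{\lambda_b}\sigma_b$. By \cite{MW1} there are only two possible sources of poles.

First, $L^S(1+s,\sigma_a\x\sigma_b^\vee)$ has a simple pole where $\nu^s\sigma_a\simeq\sigma_b$. At such a point the corank one Eisenstein series vanishes, because its intertwining operator equals $-1$.

Second, the corank one series has a simple pole where $\nu^s\sigma_a\simeq\nu\sigma_b$. At every place its residue factors through the Langlands quotient of $\nu\sigma_{b,v}\x\sigma_{b,v}$, up to a common twist. By assumption $F_{v_2}^{Q_1}$ is a Laurent polynomial. A minimal chain from $Q_1$ to $Q''$ transposes only pairs with large difference, so $F_{v_2}^{Q''}$ is regular at our point. The section $F_{v_2}^{Q'}$ is obtained from it by the operator induced from
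$$\Phi:\sigma_{b,v_2}\x\nu\sigma_{b,v_2}\to\nu\sigma_{b,v_2}\x\sigma_{b,v_2}.$$
This operator is regular at our point by Lemma \ref{lattice}. It is not surjective: the two sides have the same length, and they are not isomorphic, since they are reducible and the Langlands quotient of the target is the socle of the source. So its image maps to zero in the Langlands quotient, and the residue vanishes.
\end{proof}

Hence the two integrals \eqref{unfold} are equal for all $\phi$, and $\theta_P=\theta_Q$. Evaluating at $m=1$ we obtain Theorem \ref{poisson}. \qed

\section{Some further questions}\label{questions}

\subsection{Boundary terms}
By Theorem \ref{main}(1) it makes sense to speak of the support in $\oX_P(\bbA)$ of a functional on $\calS(\oX_P(\bbA))$. We expect that there is a family of functionals which is compatible with the operators $\Phi_{P,Q}$, is supported on the rational points of $\oX_P$, and is given by evaluation at the points of $X_P(k)$. This would remove the local conditions from Theorem \ref{poisson}. We have not proved it.

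\subsection{Other groups}
Claim \ref{known}(3) fails for a general reductive group, where tempered representations need not be generic. So Definition \ref{def} has to be modified. The description in Theorem \ref{main}(3) makes sense whenever suitable $\gamma$-factors are available, and it would be interesting to know whether it always gives a local space containing $\calS_c(X_P)$.

\subsection{Archimedean fields}
To state Theorem \ref{poisson} over number fields one needs an archimedean version of Theorem \ref{main}. Part (3) suggests a definition, with bounded support replaced by rapid decay.

\end{document}
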